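\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\RP}{\mathbb{R}\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}

\title[Continua of non-displaceable Lagrangian tori]{Continua of non-displaceable Lagrangian tori in~$\CP^n$ and in monotone toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We vary an area parameter of a monotone Lagrangian torus, and compensate for the loss of monotonicity by a valuation on the coefficients of Floer homology, $p$-adic in the case of~$\CP^n$. This gives a continuum of disjoint non-displaceable Lagrangian tori, and infinite-dimensional flats for Hofer's metric, for every monotone toric manifold of dimension at least four. For~$\CP^n$ it also gives a continuum of Calabi quasimorphisms.
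\end{abstract}

\maketitle

\section{Introduction}

Multiply the first two homogeneous coordinates of~$\RP^2\subset\CP^2$ by~$e^{i\alpha}$, with $0<\alpha<\pi$. The new copy of~$\RP^2$ meets the old one at a point and along a circle. Abreu and Gadbled~\cite{AG} resolve both intersections by Lagrangian surgery and obtain a torus. If lines have area~$3$, this torus bounds a disc of Maslov index~$2$ whose area~$b$ is close to~$3\alpha/2\pi$. On the other generators of the relative homology the area is half the Maslov index, so the angle controls the only obstruction to monotonicity. They adjust it to get $b=1$ and recover the exotic torus of Chekanov and Schlenk~\cite{CS}. The other angles give, up to Hamiltonian isotopy, the tori~$\Theta_b$ that we study in~$\CP^2$.

A subset is \emph{displaceable} if some Hamiltonian diffeomorphism maps it off itself. Fukaya, Oh, Ohta and Ono~\cite{FOOO12} found a continuum of disjoint non-displaceable tori in~$\CP^1\times\CP^1$, and Vianna~\cite{Vi} extended this to~$(\CP^1)^{2m}$. Their proofs rely on bulk deformations of Floer homology. In~$\CP^2$ the natural candidates for such a continuum are the~$\Theta_b$ with $1<b<3/2$, which also appear in~\cite{Au,Wu}, but bulk deformations of degree two do not detect them. Tonkonog and Vianna~\cite{TV} noticed that the boundaries of their smallest holomorphic discs cancel modulo~$8$. They deduced that~$\Theta_b$ cannot be displaced from the Clifford torus when $b\geq4/3$, and left open whether these tori can be displaced from themselves.

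The construction has an analogue in~$\CP^n$. With lines of area~$n+1$, it gives pairwise disjoint Lagrangian tori~$\Theta_b$ for $0<b<1+1/n$. We answer the question in every dimension:

\begin{thmintro}\label{thm:A}
Let $n\geq2$. The torus $\Theta_b\subset\CP^n$ is displaceable if and only if $b<1$. For $b\geq1$ it also meets every Hamiltonian image of the Clifford torus.
\end{thmintro}

Entov and Polterovich~\cite{EP03} constructed a Calabi quasimorphism on~$\Ham(\CP^n)$, that is, a homogeneous quasimorphism which agrees with the Calabi invariant on Hamiltonians with displaceable support. A continuum of them is known for~$\CP^1\times\CP^1$ (see~\cite{FOOO19}). For projective spaces, the closest work we know is that of Kawamoto and Shelukhin~\cite{KS}, who use the dependence of spectral invariants on the characteristic of the ground field. This offers countably many choices.

\begin{thmintro}\label{thm:B}
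For $n\geq2$, the group $\Ham(\CP^n)$ carries linearly independent Calabi quasimorphisms indexed by $b\in[1,1+1/n)$. They are Lipschitz for Hofer's metric.
\end{thmintro}

Recall that the Hofer norm~$\|\phi\|$ is the infimum of $\int_0^1\osc H_t\,dt$ over the Hamiltonians generating~$\phi$, where $\osc=\max-\min$. Flats of arbitrarily large dimension in~$\Ham(\CP^1)$ were found in~\cite{CGHS,PS}. To our knowledge, infinite-dimensional flats were not known in~$\Ham(\CP^n)$ for any $n\geq2$. We obtain them in a wider setting:

\begin{thmintro}\label{thm:C}
Every closed monotone toric manifold~$M$ of real dimension at least~$4$ contains a continuum of pairwise disjoint non-displaceable Lagrangian tori. Moreover, there is an isometric group embedding of $(C_c^\infty(0,1),\osc)$ into~$\Ham(M)$ with Hofer's metric.
\end{thmintro}

In Floer theory a disc of area~$A$ is weighted by a coefficient of valuation~$A$. Nonzero integers usually have valuation zero, but the energy estimates only need their valuation to be non-negative. In~$\CP^n$ our tori have nonzero Floer homology as soon as the valuation~$\nu$ satisfies
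$$b=1+\nu(n),$$
and for $b\geq 1$ a multiple of a $p$-adic valuation, with~$p$ dividing~$n$, does this. The divisibility behind this equation is, for $n=2$, the one observed in~\cite{TV}. Novikov rings over~$\zz$ are used in~\cite{FOOO13}, and $p$-adic coefficients appear for other purposes in~\cite{Se}.

Section~\ref{sec:tori} describes the tori and their holomorphic discs. Section~\ref{sec:floer} gives a criterion for non-displaceability over an arbitrary valued field of characteristic zero. In Section~\ref{sec:appl} we choose the field, first for a general toric manifold and then for~$\CP^n$.

\section{The tori}\label{sec:tori}

\subsection{A model at a vertex of the moment polytope}

Throughout, $(M,\omega)$ is a closed toric manifold of dimension $2n\geq4$ with $[\omega]=c_1(M)$. We write~$\mu$ for the Maslov index. Let $v_1,\dots,v_N$ be the primitive inward normals of the moment polytope~$\Delta$, and $D_1,\dots,D_N$ the toric divisors. Intersection with the~$D_r$ identifies
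\begin{equation}\label{eq:H2}
H_2(M)=\Big\{k\in\zz^N \ \Big|\ \sum k_rv_r=0\Big\}.
\end{equation}

Choose a vertex of~$\Delta$, and coordinates in which it is the origin and $v_i=e_i$ for $i\leq n$. From now on the index~$i$ runs over $1,\dots,n$, the index~$j$ over $n+1,\dots,N$, and~$r$ over both ranges. By monotonicity, the point $\one=(1,\dots,1)$ is at affine distance~$1$ from every facet. So~$\Delta$ is defined by
$$\lambda_i(m)=m_i\geq0,\qquad \lambda_j(m)=\langle v_j,m\rangle+1+d_j\geq0,\qquad\text{where } d_j=-\langle v_j,\one\rangle .$$
Since $\lambda_j(0)>0$, the integers~$d_j$ are non-negative. The diagonal leaves~$\Delta$ at the point~$b_{\max}\one$, where
$$b_{\max}=1+1/\max_j d_j .$$
For~$\CP^n$ there is a single index~$j$, and $d_j=n$.

\subsubsection*{The construction}

The open set $U=M\setminus\bigcup D_j$ is equivariantly symplectomorphic to a star-shaped domain of~$\cc^n$, with $m_i=\pi|z_i|^2$. Let $\TT\cong(S^1)^{n-1}$ be the group of diagonal unitary matrices of determinant~$1$. Consider the sector of the diagonal line
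$$S=\left\{(\zeta,\dots,\zeta)\ \middle|\ 0<\arg\zeta<2\pi/n,\ \ 0<\pi|\zeta|^2<b_{\max}\right\}\subset U,$$
which has area~$b_{\max}$. If $\gamma_b\subset S$ is a smooth simple closed curve enclosing area~$b$, we set
$$\Theta_b=\TT\cdot\gamma_b .$$
The $\TT$-invariant function $f=z_1\cdots z_n$ is injective on~$S$, and~$S$ lies in a level set of the moment map of~$\TT$ and in the region where~$\TT$ acts freely. Hence~$\Theta_b$ is an embedded Lagrangian torus. Hamiltonian isotopies of~$S$ lift to~$M$, so its Hamiltonian isotopy class depends only on~$b$. We identify~$S$ symplectically with an open disc and take the~$\gamma_b$ to be the concentric circles. The tori $\Theta_b$, $0<b<b_{\max}$, are then pairwise disjoint.

\subsubsection*{The relation with the surgery}

In~$\CP^2$, the closure of the $\TT$-orbit of a ray of~$S$ is a copy of~$\RP^2$. Two rays making an angle~$\alpha$ bound a lune of area $3\alpha/2\pi$. The two surgeries of~\cite[Section~4.2]{AG} round the corners of this lune, and the surgered torus is the orbit of the rounded boundary. In a general toric manifold $\Theta_b$ has a similar description, the orbit of a ray being now a Lagrangian cone over~$\TT$. Tori of this form also occur in~\cite{CS,PT,Vi}.

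\subsection{Areas and Maslov indices}

Fix~$b$ and write $L=\Theta_b$.

\subsubsection*{The complex structure}

Invariant K\"ahler structures on~$(M,\omega)$ are described by Hessians of functions on~$\Delta$ (see~\cite{Ab}). Up to a constant factor, Guillemin's structure has Hessian $\sum_r v_r\otimes v_r/\lambda_r$, and the first~$n$ terms alone give the flat structure of~$\cc^n$. Multiply the $j$-th term by~$\eta(\lambda_j)$, where $\eta\geq0$ equals~$1$ near~$0$ and vanishes on~$[\varepsilon,\infty)$. The result is a positive definite Hessian, and its potential differs from Guillemin's by a function smooth on~$\Delta$. By the Cauchy--Binet formula, its determinant times $\prod\lambda_r$ is smooth and positive on~$\Delta$, because the normals of the facets through a point can be completed to a basis by some of the~$e_i$. These are the conditions under which~\cite{Ab} provides an invariant compatible complex structure~$J$.

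For~$\varepsilon$ small we get holomorphic toric coordinates $(U,J)\cong\cc^n$ which agree with the~$z_i$ near~$L$ and near the disc bounded by~$\gamma_b$. We keep the names $z_i$ and~$f$ for the holomorphic functions. Then
$$L=\{|z_1|=\dots=|z_n|,\ f\in C\},$$
where $C=f(\gamma_b)$ is a simple closed curve with~$0$ on its outside.

\subsubsection*{Intersection numbers}

The function~$f$ is meromorphic on~$M$, with divisor $\sum D_i-\sum d_jD_j$. Choose a point~$c$ inside~$C$ and let~$Q$ be the effective divisor $\operatorname{div}(f-c)+\sum d_jD_j$. It is disjoint from~$L$, and it contains the points where~$f$ is indeterminate. For $\beta\in H_2(M,L)$, put
$$k_0(\beta)=\beta\cdot Q,\qquad k_r(\beta)=\beta\cdot D_r .$$
The group $H_2(M,L)$ is generated by classes of three kinds.
\begin{itemize}
\item The classes coming from~$H_2(M)$ have $k_0=\sum k_i$ and $\omega=\mu/2=\sum k_r$.
\item The disc bounded by~$\gamma_b$ in~$S$ has $k_0=1$, all $k_r=0$, area~$b$ and Maslov index~$2$.
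\item The discs in~$U$ bounded by orbits of circles of~$\TT$ have $k_0=k_j=\sum k_i=0$. Their area vanishes since the~$|z_i|$ are equal, and their Maslov index vanishes since $\TT\subset SU(n)$.
\end{itemize}
Therefore
\begin{equation}\label{eq:area}
\frac{\mu}{2}=k_0+\sum_j k_j,\qquad \omega=b\,k_0+(1-b)\sum_i k_i+\sum_j k_j .
\end{equation}

\begin{lem}\label{lem:inflate}
If $b\geq1$, there is a K\"ahler form~$\omega'$ on~$(M,J)$ which equals~$\omega$ near~$L$ and for which~$L$ is monotone.
\end{lem}

\begin{proof}
The class~$[\omega]$ is dual to $\sum(1+d_j)D_j$. So $\omega|_U=dd^c\rho$ for a smooth function~$\rho$ on~$U$ tending to~$+\infty$ at~$M\setminus U$. Let~$g$ be a smooth convex function with $g(t)=t$ for $t\leq\max_L\rho+1$ and $g'(t)=b$ for large~$t$. The form $\omega'=dd^c(g\circ\rho)$ is K\"ahler on~$U$ and equals~$b\omega$ near~$M\setminus U$. It thus extends to~$M$, in the class~$b[\omega]$. By Stokes' theorem, discs in~$U$ with boundary on~$L$ have the same area for both forms. Hence $\omega'=b\mu/2$ on the three kinds of generators.
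\end{proof}

\subsection{The discs of Maslov index two}

The following count goes back to~\cite{Au} for~$\CP^2$; see~\cite{PT,Vi} for higher dimensions. We include a proof. Tori carry the spin structure of their translation-invariant framing.

\begin{lem}\label{lem:discs}
Let $y\in L$. Up to reparametrisations fixing~$1$, the $J$-holomorphic discs $u:(\DD,\partial\DD)\to(M,L)$ of Maslov index~$2$ with $u(1)=y$ are:
\begin{itemize}
\item one disc with $k_0=1$ and all $k_r=0$;
\item for each~$j$ and each map $\iota:\{1,\dots,d_j\}\to\{1,\dots,n\}$, one disc with $k_j=1$, with $k_i=\#\iota^{-1}(i)$ for all~$i$, and with the other intersection numbers zero.
\end{itemize}
They are regular, and each contributes~$+1$ to the degree of the boundary evaluation map.
\end{lem}

\begin{proof}
By~\eqref{eq:area} and positivity of intersections, one of $k_0,k_{n+1},\dots,k_N$ equals~$1$ and the others vanish. In particular~$u$ avoids the indeterminacy points of~$f$, which lie both on~$Q$ and on some~$D_j$. By the argument principle, $F=f\circ u$ takes each value inside~$C$ exactly~$k_0$ times, and each value outside~$C$, including~$\infty$, exactly $\sum d_jk_j$ times. The meromorphic functions $(z_i/z_n)\circ u$ have modulus~$1$ on~$\partial\DD$, so they are determined by their divisors and by~$y$. Together with~$F$ and~$y$, they determine~$u$.

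If $k_0=1$, then~$F$ is a biholomorphism onto the inside of~$C$. It has no zero, so the ratios are constant and~$u$ is a $\TT$-translate of the disc bounded by~$\gamma_b$.

If $k_j=1$, reparametrise so that $u(0)\in D_j$. When $d_j=0$, the function~$F$ is constant. Otherwise it is a proper map of degree~$d_j$ onto the outside of~$C$, with a single pole. In both cases $F(w)=R(w^{d_j})$, where~$R$ is the Riemann map onto the outside of~$C$ with $R(0)=\infty$ and $R(1)=f(y)$. This function has~$d_j$ simple zeros. Each is sent by~$u$ to exactly one~$D_i$, which defines~$\iota$, and~$\iota$ determines the divisors of the ratios. Conversely, given~$\iota$, let $B_1,\dots,B_{d_j}$ be the Blaschke factors of these zeros, and let~$E$ be an $n$-th root of the nowhere vanishing holomorphic function $w^{d_j}F/\prod B_l$. Put
$$z_i(w)=E(w)\,w^{\langle v_j,e_i\rangle}\prod_{\iota(l)=i}B_l(w).$$
This map extends over~$0$ and meets the open orbit of~$D_j$ transversally there. Its boundary lies on~$L$, and a $\TT$-translate of it sends~$1$ to~$y$.

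For regularity, we complete~$\partial_\theta u$ to a frame of~$TL$ along~$\partial\DD$ by $n-1$ vector fields of the complexified torus action. If~$F$ is not constant, we take generators of~$\TT$. If~$F$ is constant, the boundary of~$u$ is an orbit of a circle of~$\TT$. We then take $n-2$ complementary generators of~$\TT$, and one field tangent to~$L$ and transverse to the $\TT$-orbit at~$y$; by commutativity it stays so along that orbit. With~$du$, these fields define a holomorphic map of bundle pairs
$$(T\DD,T\partial\DD)\oplus(\cc,\rr)^{n-1}\longrightarrow(u^*TM,u^*TL).$$
It is invertible on the boundary and both sides have Maslov index~$2$, so it is an isomorphism. Moreover the frame is homotopic to a translation-invariant one. The linearised problem, with its spin structure, is thus that of a coordinate disc of a product torus in~$\cc^n$. This disc is regular and contributes~$+1$ (see~\cite{Cho}).
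\end{proof}

\section{Floer theory over a valued field}\label{sec:floer}

By a \emph{valued field} we mean a field~$K$ of characteristic zero, complete for a non-Archimedean valuation $\nu:K\to\rr\cup\{+\infty\}$ with countable value group. Necessarily $\nu\geq0$ on~$\zz$, but a prime may have positive valuation.

A basis~$(x_l)$ of a finite-dimensional $K$-vector space and real numbers~$\ell(x_l)$ define a \emph{level}
$$\ell\Big(\sum a_lx_l\Big)=\max_l\big(\ell(x_l)-\nu(a_l)\big).$$
Any basis for which this formula holds is called orthogonal. A nonzero vector can be exchanged with a basis vector realising its level, and the new basis is still orthogonal. By induction, every flag of subspaces has an adapted orthogonal basis. In particular, the level attains a finite minimum on each affine subspace not containing~$0$.

\subsection{Spectral invariants}\label{sec:spec}

We write~$\phi_H$ for the time-one map of~$H$, and $H\#G$ and~$\overline H$ for the Hamiltonians of the composed and inverse flows. Hamiltonians are made periodic by reparametrising time when needed.

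For non-degenerate~$H$, let~$CF(H)$ be the Floer complex generated over~$\zz$ by the capped orbits~$[x,w]$, with caps taken up to homology. The action is
$$\mathcal A_H[x,w]=\int_0^1H_t(x(t))\,dt-\int w^*\omega .$$
As~$M$ is monotone, $CF(H)$ is a free complex of finite rank over $\Lambda=\zz[H_2(M)]$, where~$e^A$ glues~$A$ to the cap. The PSS isomorphism identifies its homology with the quantum homology $H_*(M)\otimes\Lambda$, whose unit is~$[M]$. We use the classical continuation maps, pair-of-pants product and Poincar\'e duality (see~\cite[Chapter~12]{MS} and~\cite{Za}).

A \emph{weight} on~$H_2(M)$, or on~$H_2(M,L)$, is a homomorphism~$\chi$ from this group to~$K^\times$ such that
$$\nu(\chi(\beta))=\omega(\beta)\quad\text{for all }\beta .$$
It makes~$K$ a $\Lambda$-algebra. The action then defines a level on $CF(H)\otimes_\Lambda K$, independent of the caps used to form a basis. For a nonzero $a\in H_*(M;K)$, let $c_\chi(a,H)$ be the least level of a cycle representing~$a$, and put $c_\chi(H)=c_\chi([M],H)$.

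Continuation maps and products have integer coefficients on capped orbits, and multiplying by an integer does not raise the level. So their usual action estimates hold for the level, and give
\begin{gather}
\int_0^1\min(H_t-G_t)\,dt\leq c_\chi(a,H)-c_\chi(a,G)\leq\int_0^1\max(H_t-G_t)\,dt,\label{eq:cont}\\
c_\chi(a*a',H\#G)\leq c_\chi(a,H)+c_\chi(a',G).\label{eq:tri}
\end{gather}
By~\eqref{eq:cont}, $c_\chi$ extends to all Hamiltonians. Small Morse functions show that $c_\chi(a,0)\leq0$ for $a\in H_*(M;\zz)$. With~\eqref{eq:tri} this gives $c_\chi(0)=0$, and hence $c_\chi(H)\leq\int\max H_t\,dt$.

Suppose that~$G$ generates a loop~$(g_t)$ based at the identity. For a small Morse function~$h$, the orbits of~$G\#h$ are the~$g_t(y)$ with~$y$ critical for~$h$. By monotonicity, such an orbit, capped so as to have degree~$d$, has action
$$I(G)+h(y)+\tfrac12(d-\ind y).$$
Here~$I$ is, up to sign, the mixed action--Maslov homomorphism of Polterovich~\cite{Po}. It does not involve~$\chi$, and $I(\overline G)=-I(G)$. Since~$[M]$ is represented by an integral cycle of degree~$2n$, we get
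\begin{equation}\label{eq:loop}
c_\chi(G)\leq I(G)+n .
\end{equation}

\subsection{Balanced tori}

We call a Lagrangian torus $L\subset(M,\omega)$ \emph{balanced} by a weight $\chi:H_2(M,L)\to K^\times$ if the following two conditions hold.
\begin{enumerate}
\item[(i)] There is a symplectic form~$\omega'$, equal to~$\omega$ near~$L$, for which~$L$ is monotone, and some $\omega'$-compatible almost complex structure~$J$ is tamed by~$\omega$.
\item[(ii)] Let~$n_\beta$ be the signed number of holomorphic discs in the class~$\beta$ through a generic point of the monotone torus $L\subset(M,\omega')$. Then
$$\sum_{\mu(\beta)=2}n_\beta\,\chi(\beta)\,\partial\beta=0\quad\text{in }H_1(L;K).$$
\end{enumerate}
Condition~(i) is a form of Fukaya's trick. A Hamiltonian image of a balanced torus is balanced, by a weight with the same restriction to~$H_2(M)$.

The next statement says that balanced tori are heavy in the sense of~\cite{EP09}. We follow the closed--open argument used for monotone Lagrangians (see~\cite{Al,LZ}). The two roles of monotonicity are now separated: $\omega'$ excludes disc bubbles, and~$\nu$ makes the sums converge.

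\begin{thm}\label{thm:heavy}
If~$L$ is balanced by~$\chi$, there is a constant~$C_L$ such that
$$c_\chi(H)\geq\min_LH-C_L\qquad\text{for all }H\in C^\infty(M).$$
\end{thm}

\begin{proof}
\emph{The complex of~$L$.} Fix a small Hamiltonian~$G$, supported where $\omega=\omega'$, whose chords on~$L$ are non-degenerate. Fix generic $\omega'$-compatible structures $J_t$, $t\in[0,1]$, with $J_0=J_1=J_L$, so close to~$J$ that~$\omega$ tames them. These data define the Floer complex of the monotone torus $L\subset(M,\omega')$, which is free of finite rank over $\zz[H_2(M,L)]$ (see~\cite{Za}). Let~$\mathcal C$ be its tensor product with~$K$ by means of~$\chi$.

For a monotone torus, condition~(ii) implies $H(\mathcal C)\cong H_*(L;K)$ (see~\cite{Bu} and \cite[Section~3.3]{BC}). Indeed, the spectral sequence from~$H_*(L;K)$ to~$H(\mathcal C)$ is multiplicative. Its first differential on~$H_{n-1}(L;K)$ is the intersection with the cycle in~(ii), the later ones vanish there for degree reasons, and $H_{n-1}(L;K)$ generates the intersection ring. This does not involve~$\nu$. In particular the unit $e\in H(\mathcal C)$ is nonzero.

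We give~$\mathcal C$ the level defined by the action~$\mathcal A_G$ of capped chords, \emph{computed with~$\omega$}. Let $\ell(e)\in\rr$ be the least level of a cycle representing~$e$.

\emph{The equation.} Let $H^0\in C^\infty(M)$ vanish on~$L$, and let~$H^1$ be a non-degenerate Hamiltonian with $|H^1-H^0|\leq1$. Let~$\Sigma$ be the disc with an interior puncture, the input, and a boundary puncture, the output. Fix coordinates~$(s,t)$ on both ends, and a closed $1$-form~$\sigma$ equal to~$dt$ on the cylindrical end and to~$0$ on the strip-like end. Consider the $1$-form with values in Hamiltonians
$$\mathcal H=H^0\sigma+\kappa_1(s)\,(H^1-H^0)\,dt+\kappa_2(s)\,G\,dt .$$
Here $\kappa_1$ and~$\kappa_2$ are monotone cut-off functions supported in the cylindrical and strip-like ends respectively, and equal to~$1$ near the punctures. On vectors tangent to~$\partial\Sigma$, the values of~$\mathcal H$ vanish on~$L$. Its curvature comes only from the derivatives of the cut-offs.

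Choose $\omega$-tame structures~$J_z$, $z\in\Sigma$, equal to~$J_L$ on~$\partial\Sigma$ and to those of the two Floer complexes near the punctures. We consider the finite-energy solutions of
$$(du-X_{\mathcal H})^{0,1}=0,\qquad u(\partial\Sigma)\subset L,$$
where Hamiltonian vector fields are taken with respect to~$\omega$. After a small generic perturbation of the data in a compact part of the interior of~$\Sigma$, all solutions are regular. For a solution from an orbit~$x$ to a chord~$y$, the energy identity gives
\begin{equation}\label{eq:energy}
0\leq E(u)\leq\mathcal A_{H^1}[x,w]-\mathcal A_G[y,w\#u]+C_0,\qquad C_0=2+\max|G| .
\end{equation}

\emph{Compactness.} Take a sequence of solutions of index at most~$1$ and of bounded energy. Its Gromov--Floer limit consists of one solution on~$\Sigma$, Floer cylinders, Floer strips and bubbles. Components of the first three kinds are regular, so their indices are non-negative. A nonconstant sphere has positive $\omega$-area, hence $c_1\geq1$. A nonconstant disc is $J_L$-holomorphic and so has positive $\omega'$-area; its Maslov index is then positive and even. Each such bubble would contribute at least~$2$ to the index, so there is none. Consequently there are finitely many solutions of index~$0$ below any energy bound. In each homology class, the solutions of index~$1$ are compactified by ordinary breaking alone.

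\emph{The chain map.} Define $\Phi:CF(H^1)\otimes_\Lambda K\to\mathcal C$ by
$$\Phi[x,w]=\sum_u\pm[y,w\#u],$$
summing over the solutions of index~$0$ with their usual signs. Once a cap is fixed for each orbit and chord, a matrix entry of~$\Phi$ has the form $\sum_u\pm\chi(\beta_u)$, with $\beta_u\in H_2(M,L)$. By~\eqref{eq:energy}, an upper bound on $\nu(\chi(\beta_u))=\omega(\beta_u)$ bounds~$E(u)$ and so leaves finitely many terms. The series therefore converges in~$K$. Counting the ends of the one-dimensional spaces, class by class, shows that~$\Phi$ is a chain map. By~\eqref{eq:energy} again, $\ell(\Phi\xi)\leq\ell(\xi)+C_0$ for every chain~$\xi$.

\emph{The unit.} The PSS cycle of~$[M]$ counts rigid solutions on a plane with an output end. Gluing this plane to~$\Sigma$ gives a disc with one output puncture. Deform the glued data to data which define~$e$, with Hamiltonian term supported where $\omega=\omega'$ and almost complex structures close to~$J$. We do so through generic $\omega$-tame data, fixed near the puncture and with $J_z=J_L$ on the boundary. The parametrised spaces of dimension $0$ and~$1$ have no bubbles, by the same index count. The curvature is bounded along the deformation, so their counts converge as before. Hence~$\Phi$ sends~$[M]$ to~$e$ in homology.

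It follows that $\ell(e)\leq c_\chi(H^1)+C_0\leq c_\chi(H^0)+C_0+1$, where $\ell(e)$ and~$C_0$ do not depend on~$H^0$. For an arbitrary~$H$, the function $H-\min_LH+1$ is positive near~$L$, so it dominates some smooth~$H^0$ vanishing on~$L$. We conclude by~\eqref{eq:cont}.
\end{proof}

\begin{thm}\label{thm:hofer}
Let $L$ and~$L'$ be balanced tori, possibly over different valued fields. Then
$$\|\phi_H\|\geq\min_LH-\max_{L'}H\qquad\text{for all }H\in C^\infty(M).$$
In particular, a balanced torus is non-displaceable.
\end{thm}

\begin{proof}
Let $\chi,\chi'$ be the weights, let $k\geq1$, and let~$F$ be any Hamiltonian generating~$\phi_H^k$. Then $G=(kH)\#\overline F$ generates a loop, $kH=G\#F$ and $-kH=\overline F\#\overline G$. Theorem~\ref{thm:heavy}, \eqref{eq:tri} and~\eqref{eq:loop} give
\begin{align*}
k\big(\min_LH-\max_{L'}H\big)-C_L-C_{L'}&\leq c_\chi(kH)+c_{\chi'}(-kH)\\
&\leq c_\chi(G)+c_{\chi'}(\overline G)+c_\chi(F)+c_{\chi'}(\overline F)\\
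&\leq 2n+\int_0^1\osc F_t\,dt .
\end{align*}
Take the infimum over~$F$, use $\|\phi_H^k\|\leq k\|\phi_H\|$, divide by~$k$ and let~$k$ tend to infinity.

Now suppose that~$\psi$ displaces~$L$, and hence a neighbourhood~$V$ of~$L$. Let~$H$ be supported in~$V$ and equal to~$1$ on~$L$. The function $k(H-H\circ\psi^{-1})$ generates the commutator of $\phi_H^k$ and~$\psi$, whose norm is at most~$2\|\psi\|$. The inequality for $L'=\psi(L)$ bounds this norm below by~$2k$, which is absurd for large~$k$.
\end{proof}

\section{Construction of the weights}\label{sec:appl}

\subsection{Case of a monotone toric manifold}

\begin{thm}\label{thm:balanced}
If the chosen vertex satisfies $\sum d_j\geq2$, then~$\Theta_b$ is balanced for every $b\in[1,b_{\max})$. Such a vertex always exists.
\end{thm}

\begin{proof}
Let~$o$ be the point of~$\Delta$ at distance~$1$ from all facets. For a vertex~$V$, with its own integers~$d_j$, we have $\langle\sum_rv_r,o-V\rangle=n-\sum d_j$. Since~$o$ is a convex combination of the vertices, this number is non-positive for some~$V$. That vertex has $\sum d_j\geq n\geq2$.

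Condition~(i) is Lemma~\ref{lem:inflate}. The two lemmas below produce a weight satisfying~(ii).
\end{proof}

\begin{lem}\label{lem:weight}
Let $b\in[1,b_{\max})$. Suppose that $t_1,\dots,t_N$ lie in a valued field and satisfy
$$\sum_r t_rv_r=0,\qquad \nu(t_r)=1\ \text{ for all }r,\qquad \nu(t_1+\dots+t_n)=b .$$
Put $s=t_1+\dots+t_n$. Then~$\Theta_b$ is balanced by
$$\chi=s^{k_0}\prod_i(t_i/s)^{k_i}\prod_jt_j^{k_j}.$$
\end{lem}

\begin{proof}
By~\eqref{eq:area}, $\chi$ is a weight. Pairing the linear relation with~$\one$ gives $s=\sum d_jt_j$. Consider the class
$$Z=\sum_{\mu(\beta)=2}n_\beta\,\chi(\beta)\,\beta\in H_2(M,L;K),\qquad L=\Theta_b .$$
The numbers~$n_\beta$ are given by Lemma~\ref{lem:discs}. As $\sum_i t_i/s=1$, summing over the maps~$\iota$ yields
$$k_0(Z)=s,\qquad k_j(Z)=t_j,\qquad k_i(Z)=\sum_jd_jt_j\,\frac{t_i}{s}=t_i .$$
By~\eqref{eq:H2} there is a class $A\in H_2(M;K)$ with $k_r(A)=t_r$ for all~$r$, and then $k_0(A)=s$. Thus $Z$ and~$A$ have the same intersection numbers.

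The space $H^1(L;\qq)$ is spanned by the winding numbers of the~$z_i$ and of $f-c$. By the argument principle, their values on~$\partial\beta$ are linear combinations of the intersection numbers of~$\beta$. Hence $\partial Z=\partial A=0$, which is condition~(ii).
\end{proof}

\begin{lem}\label{lem:field}
If $\sum d_j\geq2$, elements $t_1,\dots,t_N$ as in Lemma~\ref{lem:weight} exist for every $b\geq1$.
\end{lem}

\begin{proof}
Let $\xi_1,\dots,\xi_N$ be the coordinate functions on the lattice~\eqref{eq:H2}. The integral polynomials on this lattice form the factorial ring $P=\zz[\xi_{n+1},\dots,\xi_N]$. For any vertex of~$\Delta$, the~$\xi_r$ whose facets miss that vertex form a basis of the dual lattice. So each~$\xi_r$ is a primitive linear form, and is irreducible in~$P$.

Consider the nonzero linear form
$$\xi=\xi_1+\dots+\xi_n=\sum_j d_j\xi_j .$$
It differs from every~$\pm\xi_j$, because $\sum d_j\geq2$. As~$\Delta$ is compact, there is a real relation among the~$v_r$ with all coefficients positive. At such a relation $\xi>\xi_i>0$, since $n\geq2$. So~$\xi$ also differs from every~$\pm\xi_i$. Therefore~$\xi$ has an irreducible factor~$\varpi$ dividing no~$\xi_r$: take $\varpi=\xi$ if~$\xi$ is primitive, and a prime number dividing all the~$d_j$ otherwise.

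On the fraction field of~$P$, let
$$\nu=\frac{b-1}{\ord_\varpi\xi}\,\ord_\varpi .$$
Adjoin a variable~$T$, extend the valuation by $\nu(\sum a_lT^l)=\min_l(\nu(a_l)+l)$, and complete. The elements $t_r=T\xi_r$ have the required properties.
\end{proof}

When~$\varpi$ is a linear form, the weight amounts to a bulk deformation of degree two, as in~\cite{FOOO12,Vi}. For~$\CP^n$ we have $\xi=n\xi_{n+1}$, so~$\varpi$ has to be a prime number.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Rescale~$\omega$ so that $[\omega]=c_1(M)$, and take a vertex as in Theorem~\ref{thm:balanced}. By Theorem~\ref{thm:hofer}, the disjoint tori~$\Theta_b$ with $1\leq b<b_{\max}$ are non-displaceable.

Fix $1<b_0<b_1<b_{\max}$. The tori with $b\in[b_0,b_1]$ foliate a compact submanifold with boundary, so there is a smooth function~$B$ on~$M$ equal to~$b$ on each of them. For $g\in C_c^\infty(b_0,b_1)$, the functions $g\circ B$ Poisson-commute. Hence $g\mapsto\phi_{g\circ B}$ is a group homomorphism, and clearly $\|\phi_{g\circ B}\|\leq\osc g$. Theorem~\ref{thm:hofer}, applied to the tori at a maximum and at a minimum of~$g$ in~$[b_0,b_1]$, gives the opposite inequality.
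\end{proof}

\subsection{Case of the projective space}

Let $M=\CP^n$ and $1\leq b<1+1/n$. Fix a prime~$p$ dividing~$n$, and let~$K_b$ be the completion of~$\qq(T)$ for the valuation
$$\nu\Big(\sum a_lT^l\Big)=\min_{a_l\neq0}\Big((b-1)\frac{\ord_pa_l}{\ord_pn}+l\Big).$$
Lemma~\ref{lem:weight} applies with all $t_r=T$ and $s=nT$. The resulting weight sends the class of a line to~$T^{n+1}$. We write~$c_b$ for its spectral invariant.

The Clifford torus is monotone. It bounds $n+1$ families of discs of Maslov index~$2$, each with $n_\beta=1$, whose boundary classes add up to zero (see~\cite{Cho}). So it is balanced by the weight~$T^{\mu/2}$, which has the same restriction to~$H_2(M)$ and defines the same invariant~$c_b$.

The next two estimates adapt arguments of~\cite{EP03} and~\cite{Os}.

\begin{lem}\label{lem:bounds}
For every Hamiltonian~$H$ we have $0\leq c_b(H)+c_b(\overline H)\leq n+1$. If~$H$ is compactly supported in a displaceable open set, then $|c_b(H)|\leq n+1$.
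\end{lem}

\begin{proof}
The lower bound in the first claim follows from~\eqref{eq:tri}. For the upper bound, we may assume that~$H$ is non-degenerate. The complex $CF(H)\otimes_\Lambda K_b$ is graded modulo $2n+2$, and its homology in degree~$0$ is spanned by the class~$[pt]$. In this degree, choose an orthogonal basis of the boundaries, add a cycle~$x$ representing~$[pt]$, and complete to an orthogonal basis. Then $\ell(x)=c_b([pt],H)$.

By Poincar\'e duality, the complex of~$\overline H$ is the dual complex, with opposite actions. The coordinate function of~$x$ vanishes on boundaries, so it is a cycle of this dual complex. Its level is~$-\ell(x)$. It has degree~$2n$ and pairs to~$1$ with~$[pt]$, so it represents~$[M]$. Thus $c_b(\overline H)\leq-c_b([pt],H)$. On the other hand $[pt]*[\CP^{n-1}]=T^{n+1}[M]$, so~\eqref{eq:tri} gives $c_b(H)-(n+1)\leq c_b([pt],H)$. Adding the two inequalities proves the first claim.

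For the second, choose a non-degenerate~$F$ such that~$\phi_F$ displaces the support of~$H$. Put $H^\tau_t=\tau H_{\tau t}$ for $\tau\in[0,1]$. The Hamiltonians $H^\tau\#F$ have the same fixed points and the same action spectrum as~$F$, and are non-degenerate. So the continuous function $\tau\mapsto c_b(H^\tau\#F)$ takes its values in the sum of this spectrum and the value group of~$K_b$. That set is countable, hence the function is constant. It follows that
$$c_b(H)\leq c_b(H\#F)+c_b(\overline F)=c_b(F)+c_b(\overline F)\leq n+1 .$$
The same bound holds for~$\overline H$, and $c_b(H)\geq-c_b(\overline H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By~\eqref{eq:tri} and Lemma~\ref{lem:bounds},
$$0\leq c_b(H)+c_b(G)-c_b(H\#G)\leq c_b(G)+c_b(\overline G)\leq n+1 .$$
On~$\CP^n$, the homomorphism~$I$ vanishes on loops generated by Hamiltonians of mean zero; this is due to Seidel (see~\cite{Po} and \cite[Section~4.3]{EP03}). By \eqref{eq:tri} and~\eqref{eq:loop}, the values of~$c_b$ on two mean-zero Hamiltonians with the same time-one map then differ by at most~$n$. Therefore
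$$q_b(\phi_H)=\lim_{k\to\infty}\frac{c_b(H^{\#k})}{k},\qquad H\text{ of mean zero},$$
is a well-defined homogeneous quasimorphism on~$\Ham(\CP^n)$. It is $1$-Lipschitz for Hofer's metric, by~\eqref{eq:tri}, the bound $c_b(H)\leq\int\osc H_t\,dt$ for~$H$ of mean zero, and the inequality $\|\phi^k\psi^{-k}\|\leq k\|\phi\psi^{-1}\|$.

Let $\mathrm{Vol}=\int\omega^n$. If~$H$ is compactly supported in a displaceable open set, then $c_b(H^{\#k})$ is bounded by Lemma~\ref{lem:bounds}. Subtracting the mean of~$H$ gives
$$-\mathrm{Vol}\cdot q_b(\phi_H)=\int_0^1\!\!\int H_t\,\omega^n\,dt .$$
So $-\mathrm{Vol}\cdot q_b$ is a Calabi quasimorphism.

Let~$L$ be a Hamiltonian image of~$\Theta_b$ or of the Clifford torus, and let~$H$ be autonomous of mean zero. Apply Theorem~\ref{thm:heavy} to~$\pm kH$. Since $q_b(\phi^{-1})=-q_b(\phi)$, we obtain
\begin{equation}\label{eq:super}
\min_LH\leq q_b(\phi_H)\leq\max_LH .
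\end{equation}
The tori~$\Theta_b$ are disjoint, so a function of mean zero can take arbitrary constant values on finitely many of them. By~\eqref{eq:super}, the~$q_b$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $b\geq1$ the torus~$\Theta_b$ is balanced, hence non-displaceable by Theorem~\ref{thm:hofer}. Suppose that it misses a Hamiltonian image of the Clifford torus. A function of mean zero equal to~$0$ on one torus and to~$1$ on the other then contradicts~\eqref{eq:super}.

For $b<1$, we can choose~$\gamma_b$ in the part of~$S$ where $\pi|\zeta|^2<1$, which has area~$1$. The torus then lies over points $(m,\dots,m)$ with $m<1$. There the squared moduli of the homogeneous coordinates are proportional to $(n+1-nm,m,\dots,m)$, so the first coordinate is strictly the largest. Exchanging the first two coordinates is an element of $PU(n+1)\subset\Ham(\CP^n)$, and it displaces the torus.
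\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} M.~Abreu, \emph{K\"ahler geometry of toric manifolds in symplectic coordinates}, Fields Inst. Commun. 35 (2003).

\bibitem{AG} M.~Abreu and A.~Gadbled, \emph{Toric constructions of monotone Lagrangian submanifolds in $\CP^2$ and $\CP^1\times\CP^1$}, arXiv:1411.6564.

\bibitem{Al} P.~Albers, \emph{On the extrinsic topology of Lagrangian submanifolds}, Int. Math. Res. Not. (2005); erratum (2010).

\bibitem{Au} D.~Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem{BC} P.~Biran and O.~Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).

\bibitem{Bu} L.~Buhovsky, \emph{The Maslov class of Lagrangian tori and quantum products in Floer cohomology}, J. Topol. Anal. 2 (2010).

\bibitem{CS} Yu.~Chekanov and F.~Schlenk, \emph{Notes on monotone Lagrangian twist tori}, Electron. Res. Announc. Math. Sci. 17 (2010).

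\bibitem{Cho} C.-H.~Cho, \emph{Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus}, Int. Math. Res. Not. (2004).

\bibitem{CGHS} D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini, \emph{PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric}, J. Eur. Math. Soc. 26 (2024).

\bibitem{EP03} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

\bibitem{EP09} M.~Entov and L.~Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009).

\bibitem{FOOO12} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Toric degeneration and nondisplaceable Lagrangian tori in $S^2\times S^2$}, Int. Math. Res. Not. (2012).

\bibitem{FOOO13} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian Floer theory over integers: spherically positive symplectic manifolds}, Pure Appl. Math. Q. 9 (2013).

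\bibitem{FOOO19} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019).

\bibitem{KS} Y.~Kawamoto and E.~Shelukhin, \emph{Spectral invariants over the integers}, Adv. Math. 458 (2024).

\bibitem{LZ} R.~Leclercq and F.~Zapolsky, \emph{Spectral invariants for monotone Lagrangians}, J. Topol. Anal. 10 (2018).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Os} Y.~Ostrover, \emph{A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds}, Commun. Contemp. Math. 5 (2003).

\bibitem{PT} J.~Pascaleff and D.~Tonkonog, \emph{The wall-crossing formula and Lagrangian mutations}, Adv. Math. 361 (2020).

\bibitem{Po} L.~Polterovich, \emph{Hamiltonian loops and Arnold's principle}, Amer. Math. Soc. Transl. Ser. 2, 180 (1997).

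\bibitem{PS} L.~Polterovich and E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023).

\bibitem{Se} P.~Seidel, \emph{Formal groups and quantum cohomology}, Geom. Topol. 27 (2023).

\bibitem{TV} D.~Tonkonog and R.~Vianna, \emph{Low-area Floer theory and non-displaceability}, J. Symplectic Geom. 16 (2018).

\bibitem{Vi} R.~Vianna, \emph{Continuum families of non-displaceable Lagrangian tori in $(\CP^1)^{2m}$}, J. Symplectic Geom. 16 (2018).

\bibitem{Wu} W.~Wu, \emph{On an exotic Lagrangian torus in $\CP^2$}, Compos. Math. 151 (2015).

\bibitem{Za} F.~Zapolsky, \emph{The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory}, arXiv preprint (2015).

\end{thebibliography}

\end{document}
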